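\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\newcommand{\E}{\mathbb{E}}
\allowdisplaybreaks

\begin{document}
\title{\bf Weak Hilbert subspaces of $L^p$, $1\le p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It follows from the Kadec--Pe\l czy\'nski theorem that a weak Hilbert subspace of $L^p$, $2<p<\infty$, is isomorphic to a Hilbert space. We show that this fails for every $1\le p<2$, even for subspaces spanned by independent symmetric random variables. We also determine when a sequence of independent mean zero random variables spans a weak Hilbert space in $L^p$. The condition differs from the one for spanning a Hilbert space only in the order of a sum and a supremum.
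\end{abstract}

\section{Introduction}

Following Pisier \cite{pi}, call a real Banach space $X$ a {\it weak Hilbert space} if there are constants $\delta>0$ and $K<\infty$ with the following property: every finite dimensional subspace $F\subset X$ contains a subspace $F_0$ with
$$\dim F_0\ge\delta\dim F$$
which is $K$-isomorphic to a Euclidean space and is the range of a projection on $X$ of norm at most $K$. Such a space need not be isomorphic to a Hilbert space; the first example was the $2$-convexified Tsirelson space of Johnson \cite{jo}. Inside $L^p$, $2<p<\infty$, there are no examples. Indeed, by the theorem of Kadec and Pe\l czy\'nski \cite{kp}, a closed subspace of this space is either Hilbertian or contains $\ell^p$, and $\ell^p$ is not weak Hilbert.

Here we settle the corresponding question for $1\le p<2$: {\it is every weak Hilbert subspace of $L^p$ isomorphic to a Hilbert space?} To our knowledge no answer was known for any such $p$. Johnson's space and its dual are of no help, since they contain no $\ell^q$, while by Aldous' theorem \cite{al} every infinite dimensional closed subspace of $L^p$ contains some $\ell^q$. The answer is nevertheless negative, and one example works for all $p$.

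\begin{theorem}\label{th1}
There are independent symmetric random variables $Y_1,Y_2,\ldots$ with
$$|Y_n|\ge1,\qquad P(|Y_n|>x)\le 2x^{-2}\quad(x\ge1)$$
such that the $L^p$ norms, $1\le p<2$, are all equivalent on their linear span, and the closure of this span in $L^p$ is a weak Hilbert space which is not isomorphic to a Hilbert space.
\end{theorem}

We deduce this from a criterion for arbitrary independent sequences. Fix $1\le p<2$ and let $(X_n)$ be independent random variables with $\E X_n=0$ and $\|X_n\|_p=1$. Put
$$M_n(t)=\E\min\bigl(t^2X_n^2,\ t^p|X_n|^p\bigr)\qquad(t\ge0).$$
Thus $M_n(t)/t^2$ is a smoothed version of the second moment of $X_n$ truncated at level $1/t$. For $C\ge1$ and $0<s\le1$ let
\begin{equation}\label{delta}
\Delta_n(C,s)=\max_{0\le t\le1}\bigl\{M_n(st)-Cs^2M_n(t)\bigr\}.
\end{equation}
This number is nonnegative. It is positive precisely when raising some truncation level by the factor $1/s$ multiplies the truncated moment by more than $C$.

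\begin{theorem}\label{th2}
Let $1\le p<2$, let $(X_n)$ be as above and let $X$ be its closed linear span in $L^p$. Then $X$ is a weak Hilbert space if and only if
\begin{equation}\label{weak}
\sup_{0<s\le1}\ \sum_{n=1}^\infty\Delta_n(C,s)<\infty\qquad\text{for some }C\ge1,
\end{equation}
and $X$ is isomorphic to a Hilbert space if and only if
\begin{equation}\label{strong}
\sum_{n=1}^\infty\ \sup_{0<s\le1}\Delta_n(C,s)<\infty\qquad\text{for some }C\ge1.
\end{equation}
\end{theorem}

The second equivalence is a form of the usual criterion for the inclusion of one modular sequence space in another (cf.\ \cite{mu}), and is included for comparison. If the $X_n$ are identically distributed, both conditions say that $\E X_1^2<\infty$. Hence the distributions in Theorem \ref{th1} have to vary with $n$.

After Johnson's example, further non-Hilbertian weak Hilbert spaces were found by Edgington \cite{ed}, Androulakis, Casazza and Kutzarova \cite{ack}, Argyros, Beanland and Raikoftsalis \cite{abr} and Su\'arez de la Fuente \cite{su}, among others. The closest to ours are those of \cite{ed} and \cite{ack}, which are saturated with copies of $\ell^2$. All these constructions descend from Tsirelson's space, whereas the space of Theorem \ref{th1} is a Musielak--Orlicz sequence space. Non-Hilbertian spaces which embed in $L^p$ for all $p<2$ appear in Johnson and Schechtman \cite{js2}; what is new here is the weak Hilbert property.

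We note some consequences. A space is weak Hilbert if and only if it has weak type $2$ and weak cotype $2$ (see \cite{pi}), and $L^1$ has cotype $2$. In view of Kwapie\'n's theorem \cite{kw}, Theorem \ref{th1} therefore shows that weak type $2$ does not imply type $2$ for subspaces of $L^1$. It also shows that a weak Hilbert space which is stable in the sense of Krivine and Maurey \cite{km} need not be Hilbertian. Finally, $(Y_n)$ is an unconditional basis of its closed span, so by a theorem of Nielsen and Tomczak-Jaegermann \cite{nt} we obtain a non-Hilbertian subspace of $L^p$ in which every closed subspace of every quotient has a basis.

\section{Some lemmas}

The necessity of (\ref{weak}) rests on the fact that weak Hilbert spaces have Pisier's property (H), see \cite[Section 4]{pi} or \cite[Chapter 14]{pibook}. We need the following part of this result.

\begin{lemma}\label{lemH}
For every weak Hilbert space there is a constant $H\ge1$ such that
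$$\|y_1+\cdots+y_k\|\le H\sqrt k$$
for all $k$ and all normalized $1$-unconditional sequences $y_1,\ldots,y_k$ in the space.
\end{lemma}

Let $(X_n)$ be as in Theorem \ref{th2}. For a real sequence $a=(a_n)$ put
$$\|a\|=\Bigl\|\Bigl(\sum_n a_n^2X_n^2\Bigr)^{1/2}\Bigr\|_p,\qquad \Phi(a)=\sum_nM_n(|a_n|),$$
and let $Z$ be the completion of the finitely supported sequences in the norm $\|\cdot\|$. The unit vectors form a normalized $1$-unconditional basis of $Z$. In particular, $\|a\|$ is monotone in each $|a_n|$, and $|a_n|\le\|a\|$. By symmetrization and Khintchine's inequality, $\|a\|$ is equivalent to $\|\sum a_nX_n\|_p$. Thus $Z$ is isomorphic to $X$, and we may work in $Z$. The reverse Minkowski inequality in $L^{p/2}$ gives
\begin{equation}\label{lower}
\Bigl\|\sum_jy_j\Bigr\|^2\ge\sum_j\|y_j\|^2\qquad\text{for disjointly supported }y_j\in Z.
\end{equation}
The functions $M_n$ are continuous and increasing, and
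\begin{equation}\label{M}
s^2M_n(t)\le M_n(st)\le sM_n(t)\quad(0\le s\le1,\ t\ge0),\qquad \tfrac14\le M_n(1)\le1.
\end{equation}
Here the lower bound for $M_n(1)$ follows from $|x|^p\le\frac12+2\min(x^2,|x|^p)$; the other inequalities are immediate. We will often use the consequence $M_n(t)\ge t^2/4$, $0\le t\le1$.

The next lemma identifies $Z$ as a modular space. It is a special case of the inequalities of Johnson and Schechtman \cite{js1}; we include the short proof. From now on $\kappa=2^{-8}$.

\begin{lemma}\label{lemmod}
Let $a\in Z$. If $\Phi(a)\le L$, where $L\ge1$, then $\|a\|\le2L$. If $\|a\|\le\kappa$, then $\Phi(a)\le1$.
\end{lemma}

{\it Proof.} By monotone convergence we may assume that $a$ is finitely supported. Write $W_n=a_n^2X_n^2$ and $r=p/2$. Then
$$\|a\|^p=\E\Bigl(\sum W_n\Bigr)^r,\qquad
\Phi(a)=\sum\E W_n1_{\{W_n\le1\}}+\sum\E W_n^r1_{\{W_n>1\}}.$$
If $\Phi(a)\le1$, the subadditivity and concavity of $x^r$ give
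$$\|a\|^p\le\Bigl(\sum\E W_n1_{\{W_n\le1\}}\Bigr)^r+\sum\E W_n^r1_{\{W_n>1\}}\le2.$$
Since $\Phi(a/L)\le\Phi(a)/L$ by (\ref{M}), the first statement follows.

For the second it suffices, by scaling, to show that $\Phi(a)=1$ implies $\|a\|^p\ge2^{-7}$. Let $V=\sum\min(W_n,1)$. Then $\E V\le1$, and $\E V^2\le\E V+(\E V)^2\le2$ by independence. If $\E V\ge1/2$, the Paley--Zygmund inequality gives $P(V\ge1/4)\ge1/32$, and so $\|a\|^p\ge\E V^r\ge2^{-7}$. If $\E V<1/2$, then
$$\sum P(W_n>1)<\tfrac12,\qquad\sum\E W_n^r1_{\{W_n>1\}}>\tfrac12.$$
Integrating over the disjoint events $\{W_n>1,\ W_m\le1\text{ for all }m\ne n\}$ and using independence, we get $\|a\|^p\ge1/4$. This proves the lemma.

\medskip
Condition (\ref{weak}) controls one value of $s$ at a time. We now show that, after a few coordinates are discarded, it controls a very long range of values simultaneously. A self-improvement of this kind was found for general lattices with property (H) in \cite{nt}; in our setting there is a direct argument.

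\begin{lemma}\label{lemrange}
Let $C,D\ge1$ and assume that $\sum_n\Delta_n(C,s)\le D$ for all $0<s\le1$. Then there is a constant $K=K(C,D)\ge1$ with the following property. For every integer $R\ge1$ there is a set $B$ of at most $DR^2$ indices such that
\begin{equation}\label{upper}
\Bigl\|\sum_{j=1}^Nc_jy_j\Bigr\|\le K\Bigl(\sum_{j=1}^Nc_j^2\Bigr)^{1/2}
\end{equation}
for all $N\le2^{2^R}$, all real $c_j$ and all disjointly supported unit vectors $y_1,\ldots,y_N\in Z$ vanishing on $B$.
\end{lemma}

{\it Proof.} Write $\Delta_n(s)=\Delta_n(C,s)$ and let
$$B=\{n:\Delta_n(1/R)>R^{-2}\}.$$
This set has at most $DR^2$ elements. For an integer $Q\ge1$ and a number $A\ge1$, say that $\mathcal P(Q,A)$ holds if there are numbers $d_n\ge0$ with $\sum d_n\le A$ such that
\begin{equation}\label{PQ}
M_n(st)\le As^2M_n(t)+d_n\qquad(n\notin B,\ \ 0\le t\le1,\ \ 1/Q\le s\le1).
\end{equation}

We first verify $\mathcal P(R,A_0)$ with $A_0=4(C+1)+D$ and $d_n=\Delta_n(1/R)$. Let $n\notin B$, $0\le t\le 1$ and $1/R\le s\le1$. Taking $t=1$ in (\ref{delta}), we see that $M_n(1/R)\le(C+1)R^{-2}$. If $st\ge1/R$, then (\ref{M}) gives
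$$M_n(st)\le(Rst)^2M_n(1/R)\le(C+1)s^2t^2\le4(C+1)s^2M_n(t).$$
If $st<1/R$, we apply (\ref{delta}) at the point $Rst<1$. Since $Rs\ge1$, we get by (\ref{M})
$$M_n(st)\le CR^{-2}M_n(Rst)+d_n\le Cs^2M_n(t)+d_n.$$

Next we show that
\begin{equation}\label{step}
\mathcal P(Q,A)\quad\text{implies}\quad\mathcal P(2^Q,4CDA).
\end{equation}
Put
$$d_n'=d_n+AQ^{-2}\sum_{j=0}^Q\Delta_n(2^{-j}).$$
Then $\sum d_n'\le A+A(Q+1)Q^{-2}D\le3AD$. Only the range $2^{-Q}\le s<1/Q$ needs to be considered. For such $s$ choose $j\in\{0,\ldots,Q\}$ with $2^{-j-1}<Qs\le2^{-j}$. Using (\ref{PQ}) with the factor $1/Q$, and then (\ref{delta}) with the factor $2^{-j}$, we obtain for $n\notin B$
\begin{align*}
M_n(st)&\le M_n(Q^{-1}2^{-j}t)\le AQ^{-2}M_n(2^{-j}t)+d_n\\
&\le ACQ^{-2}4^{-j}M_n(t)+d_n'\le4ACs^2M_n(t)+d_n'.
\end{align*}
This proves (\ref{step}). Applying it twice, we get $\mathcal P(Q,A)$ with $Q=2^{2^R}$ and $A=(4CD)^2A_0$.

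Now let $y_1,\ldots,y_N$ be as in the lemma and assume $\sum c_j^2=1$. The numbers $s_j=\max(|c_j|,1/Q)$ lie in $[1/Q,1]$ and satisfy $\sum s_j^2\le2$. The coordinates of $\kappa y_j$ have absolute value at most $1$, and $\Phi(\kappa y_j)\le1$ by Lemma \ref{lemmod}. Since the supports are disjoint and avoid $B$, summing (\ref{PQ}) over $n$ gives
$$\Phi\Bigl(\kappa\sum s_jy_j\Bigr)\le A\sum s_j^2\Phi(\kappa y_j)+A\le3A.$$
By Lemma \ref{lemmod} and the monotonicity of the norm, (\ref{upper}) holds with $K=6A/\kappa$.

\medskip
To pass from disjoint vectors to arbitrary subspaces we follow the scheme of Johnson \cite{jo}. The approximation by disjoint vectors used below is standard, cf.\ \cite{pr}.

\begin{lemma}\label{lemsub}
Let $B$ be a set of indices, let $K\ge1$, let $k\ge1$ be an integer and put $L=\lceil4Kk^2\rceil$. Assume that (\ref{upper}) holds for all systems of $N\le L^k$ disjointly supported unit vectors vanishing on $B$. Let $F\subset Z$ be a subspace of dimension at most $k$ whose elements vanish on $B$. Then $F$ is $2K$-isomorphic to a Euclidean space and is the range of a projection on $Z$ of norm at most $2K$.
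\end{lemma}

{\it Proof.} Let $f_1,\ldots,f_m$ be an Auerbach basis of $F$, so that $\|f_i\|=1$ and $|\alpha_i|\le\|\sum_l\alpha_lf_l\|$ for all real $\alpha_l$. Put $h=\sum|f_i|$; then $\|h\|\le k$. Divide $[-1,1]^m$ into $L^m$ disjoint cubes of side $2/L$, and partition the support of $h$ into nonempty sets $A_1,\ldots,A_N$, $N\le L^k$, according to the cube containing the point $(f_i(n)/h(n))_{i\le m}$. Let $y_j$ be the normalization of $h1_{A_j}$ and let $G$ be the span of the $y_j$. Replacing each point by the center of its cube, we obtain $g_i\in G$ with $|f_i-g_i|\le h/L$. Hence for every unit vector $x\in F$ there is $g\in G$ with
\begin{equation}\label{approx}
\|x-g\|\le k^2/L\le1/(4K).
\end{equation}

Choose functionals $y_j^*$ of norm $1$, depending only on the coordinates in $A_j$, such that $y_j^*(y_j)=1$. Define $U:Z\to\ell_2^N$ by $Ux=(y_j^*(x))_{j\le N}$. Then $\|U\|\le1$ by (\ref{lower}), and $\|Ug\|_2\ge\|g\|/K$ for $g\in G$ by (\ref{upper}). For $x$ and $g$ as in (\ref{approx}) it follows that
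$$\|Ux\|_2\ge\frac{\|g\|}K-\frac1{4K}\ge\frac3{4K}-\frac1{4K}=\frac1{2K}.$$
Thus $U|_F$ is a $2K$-isomorphism onto $U(F)$. If $\Pi$ is the orthogonal projection onto $U(F)$, then $(U|_F)^{-1}\Pi U$ is the required projection.

\medskip
The last lemma is what separates (\ref{weak}) from (\ref{strong}). Like the Abel--Dini theorem, it replaces a divergent series by one which diverges more slowly.

\begin{lemma}\label{lemseries}
Let $0<w_n\le1$ with $\sum w_n=\infty$, and let $0<\eta<1$. Then there are numbers $0<w_n'\le\eta w_n$ such that $\sum w_n'=\infty$ and
\begin{equation}\label{series}
\sum_{n:\ w_n'\ge xw_n}\min(w_n',x)\le3\eta\qquad\text{for all }x>0.
\end{equation}
\end{lemma}

{\it Proof.} Let $m_0=0$. Given $m_{j-1}$, let $m_j$ be the least integer for which the sum of the $w_n$ over the block $I_j=(m_{j-1},m_j]$ is at least $m_{j-1}+1$. Since $w_n\le1$, this sum is at most $2(m_{j-1}+1)$. Put
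$$\theta_j=\frac{\eta}{m_{j-1}+1},\qquad w_n'=\theta_jw_n\quad(n\in I_j).$$
The sum of the $w_n'$ over each block lies between $\eta$ and $2\eta$, so $\sum w_n'=\infty$.

The numbers $\theta_j$ decrease strictly to $0$. If $x>\theta_1$, the sum in (\ref{series}) is empty. Otherwise $\theta_{j+1}<x\le\theta_j$ for some $j$, and the sum extends over $n\le m_j$. The block $I_j$ contributes at most $2\eta$, and all earlier blocks together contribute at most $m_{j-1}x\le\eta$. This proves (\ref{series}).

\section{Proof of Theorem \ref{th2}}

Assume first that (\ref{weak}) holds. Choose $C,D\ge1$ satisfying the hypothesis of Lemma \ref{lemrange}, and let $K$ be the constant given there. For $k\ge1$ put $R_k=\lfloor(k/(2D))^{1/2}\rfloor$. There is a $k_0$ such that
$$R_k\ge1,\qquad2^{2^{R_k}}\ge\lceil4Kk^2\rceil^k\qquad(k\ge k_0).$$
Let $F\subset Z$ have dimension $k\ge k_0$. Lemma \ref{lemrange} with $R=R_k$ gives a set $B$ of at most $k/2$ indices. The subspace $F_0$ of those elements of $F$ which vanish on $B$ has dimension at least $k/2$. By Lemma \ref{lemsub}, it is $2K$-isomorphic to a Euclidean space and $2K$-complemented in $Z$. If $1\le\dim F<k_0$, we take for $F_0$ any one dimensional subspace of $F$. Thus $Z$ is a weak Hilbert space, with $\delta=\min(1/2,1/k_0)$.

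\medskip
Conversely, let $Z$ be a weak Hilbert space, let $H$ be the constant of Lemma \ref{lemH} and put $C=24H^2/\kappa^2$. We claim that $\sum_n\Delta_n(C,s)\le1$ for every $s$. Suppose this fails for some $s$, and let $t_n\in[0,1]$ attain the maximum in (\ref{delta}). Then $\Delta_n(C,s)\le M_n(st_n)\le1$ and $Cs^2M_n(t_n)\le M_n(st_n)$. Hence there is a finite set $I$ such that the sequence $a=(t_n1_I(n))$ satisfies
\begin{equation}\label{nec}
1<\Phi(sa)\le2,\qquad1<\Phi(a)\le\frac2{Cs^2}.
\end{equation}
Since $M_n(t_n)\le1$, we can write $a=y_1+\cdots+y_k$ with disjointly supported $y_j$ such that $\Phi(y_j)\le1$. Take $k$ as small as possible. Then $\Phi(y_j)\le1/2$ for at most one $j$, and so
$$k\le2\Phi(a)+1\le3\Phi(a)\le\frac6{Cs^2}.$$
By Lemma \ref{lemmod} we have $\|y_j\|\le2$. Disjointly supported vectors are $1$-unconditional, so Lemma \ref{lemH} and the monotonicity of the norm give
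$$\|sa\|\le2Hs\sqrt k\le2H\sqrt{6/C}=\kappa.$$
Now Lemma \ref{lemmod} yields $\Phi(sa)\le1$, contrary to (\ref{nec}). This proves the first equivalence.

\medskip
Assume next that (\ref{strong}) holds, and put $d_n=\sup_s\Delta_n(C,s)$. Taking $t=1$ in (\ref{delta}), we get $M_n(s)\le Cs^2+d_n$ for $0\le s\le1$. Thus $\sum a_n^2\le1$ implies $\Phi(a)\le C+\sum d_n$. By Lemma \ref{lemmod} and (\ref{lower}), the norm of $Z$ is equivalent to that of $\ell^2$.

Finally, let $Z$ be isomorphic to a Hilbert space. Averaging over signs and using the parallelogram law, we find $H\ge1$ such that $\|a\|\le H(\sum a_n^2)^{1/2}$. Put $C=8H^2/\kappa^2$ and suppose that the sum in (\ref{strong}) exceeds $1$. As above, there are a finite set $I$ and numbers $s_n,t_n\in(0,1]$ such that the sequence $a=(s_nt_n1_I(n))$ satisfies $1<\Phi(a)\le2$ and
$$M_n(a_n)\ge Cs_n^2M_n(t_n)\ge Ca_n^2/4\qquad(n\in I).$$
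Then $\sum a_n^2\le8/C$, so $\|a\|\le\kappa$, and Lemma \ref{lemmod} gives the contradiction $\Phi(a)\le1$. Theorem \ref{th2} is proved.

\section{Proof of Theorem \ref{th1}}

Put $w_{n,0}=1$ for all $n$. For $i=1,2,\ldots$ let $(w_{n,i})_n$ be obtained from $(w_{n,i-1})_n$ by Lemma \ref{lemseries} with $\eta=4^{-i}$. Then for each $i\ge1$
\begin{equation}\label{w1}
0<w_{n,i}\le\tfrac14w_{n,i-1},\qquad\sum_nw_{n,i}=\infty,
\end{equation}
\begin{equation}\label{w2}
\sum_{n:\ w_{n,i}\ge xw_{n,i-1}}\min(w_{n,i},x)\le3\cdot4^{-i}\qquad(x>0).
\end{equation}
In particular $\sum_{i\ge1}w_{n,i}\le1/3$. Let $Y_n$ be independent symmetric random variables such that
$$P\bigl(|Y_n|=w_{n,i}^{-1/2}\bigr)=w_{n,i}\qquad(i=1,2,\ldots)$$
and $|Y_n|=1$ with the remaining probability, which is at least $2/3$. For $x\ge1$, the probability $P(|Y_n|>x)$ is the sum of those $w_{n,i}$ which are less than $x^{-2}$. By (\ref{w1}) it is at most $\frac43x^{-2}$.

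Fix $1\le p<2$ and put $\gamma=\sum_{j\ge0}2^{-(2-p)j}$. By (\ref{w1}) we have $1\le\|Y_n\|_p^p\le\gamma$. For $0<t\le1$ define
$$\nu_n(t)=\#\{i\ge0:\ w_{n,i}\ge t^2\}\ge1.$$
Consider the expectation $\E\min(t^2Y_n^2,t^p|Y_n|^p)$. The event $|Y_n|=1$ contributes between $2t^2/3$ and $t^2$. Each $i\ge1$ with $w_{n,i}\ge t^2$ contributes exactly $t^2$. The remaining $i$ contribute
$$\sum_{i:\ w_{n,i}<t^2}t^pw_{n,i}^{1-p/2}\le\gamma t^2.$$
In view of (\ref{M}), it follows that the functions $M_n$ belonging to $X_n=Y_n/\|Y_n\|_p$ satisfy
\begin{equation}\label{nu}
b^{-1}t^2\nu_n(t)\le M_n(t)\le b\,t^2\nu_n(t)\qquad(0<t\le1),
\end{equation}
where $b\ge1$ depends only on $p$.

The functions $\nu_n$ do not depend on $p$. Hence the modulars $\Phi$ belonging to two exponents in $[1,2)$ agree up to a constant factor on sequences bounded by $1$. By Lemma \ref{lemmod}, the two corresponding norms $\|\cdot\|$ are equivalent. Since the normalizing factors $\|Y_n\|_p$ are bounded above and below, the $L^p$ norms, $1\le p<2$, are all equivalent on the span of $(Y_n)$.

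\medskip
We now verify (\ref{weak}) with $C=2b^2$. Fix $0<s\le1$. Suppose that $\Delta_n(C,s)>0$ and let $t\in(0,1]$ attain the maximum in (\ref{delta}). Then (\ref{nu}) gives $\nu_n(st)>2\nu_n(t)$, and therefore $\nu_n(st)\ge\nu_n(t)+2$. Put $i=\nu_n(st)-1$. Since $i-1\ge\nu_n(t)$, the definition of $\nu_n$ shows that
$$w_{n,i}\ge s^2t^2,\qquad w_{n,i-1}<t^2.$$
Consequently $w_{n,i}\ge s^2w_{n,i-1}$ and
$$\Delta_n(C,s)\le M_n(st)\le b(i+1)s^2t^2\le b(i+1)\min(w_{n,i},s^2).$$
Grouping the indices $n$ according to the value of $i$ and applying (\ref{w2}) with $x=s^2$, we obtain
$$\sum_n\Delta_n(C,s)\le3b\sum_{i\ge1}(i+1)4^{-i}\le3b.$$
The bound does not depend on $s$. By Theorem \ref{th2}, the closed span of $(Y_n)$ in $L^p$ is a weak Hilbert space.

\medskip
It remains to show that (\ref{strong}) fails. Given any $C\ge1$, choose $i\ge1$ with $(i+1)/b\ge C+1$, and put $s_n=w_{n,i}^{1/2}$. Then $\nu_n(s_n)=i+1$. Taking $t=1$ in (\ref{delta}) and using (\ref{nu}) and $M_n(1)\le1$, we get
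$$\Delta_n(C,s_n)\ge M_n(s_n)-Cs_n^2\ge w_{n,i}.$$
By (\ref{w1}), the sum of these numbers over $n$ is infinite. Hence, by Theorem \ref{th2}, the closed span of $(Y_n)$ is not isomorphic to a Hilbert space, and Theorem \ref{th1} is proved.

\end{document}
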